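\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\dd{\mathinner{.\,.}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cOtilde}{\tilde{\cO}}
\newcommand{\Score}{\textsc{Score}}
\newcommand{\Trace}{\textsc{Trace}}

\title{Dynamic Longest Increasing Subsequence in $\cOtilde(\sqrt n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of maintaining the exact length of a longest increasing subsequence (LIS) of an $n$-element array under insertions and deletions at arbitrary positions. We give a deterministic data structure with $\cO(\sqrt n\log^{5/2}n)$ worst-case update time and $\cO(n\log n)$ space. It builds on the Voronoi diagram technique behind the edit distance oracle of Charalampopoulos, Gawrychowski, Mozes, and Weimann [ICALP 2021]. An update changes the alignment graph's scores within a single Voronoi cell, and we show how to follow the boundary of this cell across a whole block of the array in polylogarithmic time.

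The fastest previous solution known to us is randomized and takes $\cOtilde(n^{2/3})$ time per update [Kociumaka \& Seddighin, STOC 2021]. We also obtain a randomized structure that finds the exact LIS length in any range of positions and values, with $\cOtilde(n^{5/6})$ time per update and query.
\end{abstract}

\section{Introduction}

Finding a longest increasing subsequence (LIS) is one of the basic problems on sequences. Given an array $A[1\dd n]$, it asks for the largest number of entries whose values strictly increase from left to right. Equivalently, it asks for a path with the most diagonal edges in the \emph{alignment graph} of $A$ and its sorted values. The textbook algorithm scans $A$ and keeps, for each length, the smallest value that ends an increasing subsequence of that length. It takes $\cO(n\log n)$ time, which is optimal in the comparison model~\cite{Fredman}.

\subparagraph*{Dynamic LIS.}
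In the dynamic problem, an update inserts or deletes an element at an arbitrary position, and the LIS length must be reported after each update. Approximation is well understood. Following Mitzenmacher and Seddighin~\cite{MS}, a $(1+\varepsilon)$-approximation was obtained with subpolynomial update time by Kociumaka and Seddighin~\cite{KS} and with polylogarithmic update time by Gawrychowski and Janczewski~\cite{GJapprox}.

The exact problem has been more resistant. Chen, Chu, and Pinsker~\cite{CCP} handle an update in $\cOtilde(\ell)$ time, where $\ell$ is the LIS length, which may be linear in $n$. (The notation $\cOtilde$ hides factors polylogarithmic in $n$.) The first sublinear bound, and to the best of our knowledge the best one so far, is the randomized $\cOtilde(n^{2/3})$ update time of Kociumaka and Seddighin~\cite{KS}. We lower the exponent to $1/2$ and remove the randomization.

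\begin{theorem}\label{thm:main}
An array $A$ of length $n$ can be preprocessed in $\cO(n\log^2n)$ time into a deterministic data structure of size $\cO(n\log n)$ that supports the following operations, with worst-case bounds in terms of the current length $n$:
\begin{itemize}
\item insert or delete an element at any position, in $\cO(\sqrt n\log^{5/2}n)$ time;
\item return the LIS length of $A$, in $\cO(1)$ time;
\item given $j$ and $y$, return the LIS length of the elements of $A[1\dd j]$ whose values are at most $y$, in $\cO(\sqrt n\log^{3/2}n)$ time.
\end{itemize}
\end{theorem}

\subparagraph*{Alignment oracles and Voronoi diagrams.}
Our approach comes from the static edit distance oracle of Charalampopoulos, Gawrychowski, Mozes, and Weimann~\cite{CGMW}. They observed that a Voronoi cell in an alignment graph is a double staircase, so the cells cut the boundary of a rectangular piece into intervals. The endpoints of these intervals can therefore be found by binary search, without inspecting the inside of the piece. The distance queries that guide the search are answered by the part of the oracle that has already been built.

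We apply this idea to the effect of an update. Call the largest number of diagonals on a path from the origin to a vertex the \emph{score} of that vertex. An insertion adds one diagonal. The vertices whose score grows are those for which this diagonal beats every old path, and they form a Voronoi cell. The cell may be huge, but it meets each column in an interval, and all scores in it grow by exactly one. A deletion reverses this change.

We cut the array into roughly $\sqrt n$ blocks and store scores only on the columns between blocks. On each such column an update is described by the two endpoints of an interval. Our main step computes the endpoint at which a side of the cell leaves a block from the endpoint at which it enters. This is a binary search over the \emph{new} scores on the exit column. To supply these scores, each block keeps a Voronoi diagram whose sites lie on its entry column, weighted by their scores. One side of the cell shifts the weights of a suffix of the sites by the same amount, and this invalidates only $\cO(\log n)$ entries in our representation of the diagram. A block is thus crossed in $\cO(\log^3n)$ time, however many of its scores change. Only the block that contains the update needs to be recomputed from scratch.

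Several ingredients are known. Chen et al.~\cite{CCP} also use the contiguity of the changed region, but pay for each of the $\ell$ score levels that it spans. In probability, a side of the cell is the path of a second-class particle in Hammersley's process~\cite{CG}. Distances within a block come from Tiskin's algorithm~\cite{Tiskin}. We represent a diagram by a tree of envelopes in the manner of Overmars and van Leeuwen~\cite{OvL}, as was done for Monge matrices in~\cite{KMNS}.

\subparagraph*{Conditional lower bounds.}
Gawrychowski and Janczewski~\cite{GJlower} proved lower bounds for two variants of the problem. If the elements have weights, then $\cO(n^{1/2-\varepsilon})$ time per operation would refute the APSP conjecture. If a query asks for the LIS of a subarray, then $\cO(n^{1/3-\varepsilon})$ time per operation would refute the OMv conjecture. Neither result applies to Theorem~\ref{thm:main}, and we do not know whether its exponent is optimal.

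For the second variant, we are not aware of any earlier exact solution with sublinear time per operation. In Section~\ref{sec:range} we derive one from Theorem~\ref{thm:main}, even when the values are restricted as well. A \emph{range query} $(i,j,x,y)$ asks for the LIS length of the elements of $A[i\dd j]$ with values in $[x,y]$.

\begin{theorem}\label{thm:range}
There is a randomized data structure of expected size $\cOtilde(n^{4/3})$ that supports insertions, deletions, and range queries in $\cOtilde(n^{5/6})$ expected amortized time. For any fixed sequence of operations, each answer is correct with high probability.
\end{theorem}

\subparagraph*{Other related works.}
The longest common subsequence (LCS) of two strings can be maintained in $\cOtilde(n)$ time per edit~\cite{CKM}. When neither string repeats a letter, which is the setting of the Ulam metric, Theorem~\ref{thm:main} improves this to $\cOtilde(\sqrt n)$ (Corollary~\ref{cor:lcs}). Static range queries for LIS were studied by Tiskin~\cite{Tiskin} and by Karthik and Rahul~\cite{KR}. The fast construction of Voronoi diagrams in~\cite{CGMW} was recently extended to all planar graphs by Mozes and Prigan~\cite{MP}.

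\section{Preliminaries}

Values come from a totally ordered set and are compared in constant time. They need not be distinct, and ``increasing'' always means strictly increasing. We write $v^-$ for a symbol that lies just below $v$, and $\infty$ for a symbol above all values. We assume that $n$ exceeds a suitable constant, since shorter arrays can be rebuilt after each update.

\subparagraph*{Thresholds.}
For a finite multiset $T$ of values, let $T(y)$ be the number of its elements that are at most $y$. In particular, $T(v^-)$ counts the elements smaller than $v$. We write $T+a$ for $T$ with one more copy of $a$.

For a value $v$, we obtain $T\circ v$ from $T$ by removing one copy of the smallest element that is at least $v$, if there is one, and then adding $v$. This is one step of the textbook algorithm. For a sequence $B$, we obtain $T\circ B$ by applying these steps to the elements of $B$ from left to right. We call the elements of such multisets \emph{thresholds}. We will need the following standard fact for an arbitrary initial multiset.

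\begin{lemma}\label{lem:formula}
The number $(T\circ B)(y)$ is the maximum of $T(y)$ and of the numbers $T(\sigma_1^-)+k$, over all increasing subsequences $\sigma_1<\dots<\sigma_k\le y$ of $B$ with $k\ge1$. Here $y$ may be a value, a symbol $v^-$, or $\infty$.
\end{lemma}
\begin{proof}
First consider one step, with value $v$. If $y<v$, then $(T\circ v)(y)=T(y)$. Let $y\ge v$. If $T$ has no element in $[v,y]$, then $(T\circ v)(y)=T(y)+1=T(v^-)+1$. Otherwise the removed element lies in $[v,y]$, and $(T\circ v)(y)=T(y)\ge T(v^-)+1$. In both cases
\[
(T\circ v)(y)=\max\{T(y),\,T(v^-)+1\}.
\]
Now use induction on $|B|$, the empty sequence being trivial. Write $B=B'v$ and apply the one-step formula to $T\circ B'$. The term $(T\circ B')(y)$ accounts for $T(y)$ and the subsequences that avoid the last element. The term $(T\circ B')(v^-)+1$, present when $v\le y$, accounts for the subsequences that end with it.
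\end{proof}

Hence $(\emptyset\circ A)(y)$ is the LIS length of the elements of $A$ with values at most $y$, and $|\emptyset\circ A|$ is the LIS length of $A$.

\begin{example}
For $A=(3,5,2,7,4,8,1,6)$ we have $\emptyset\circ A=\{1,4,6,8\}$. The LIS length is $4$, attained by $(3,5,7,8)$. Three thresholds are at most $6$, in agreement with the subsequence $(2,4,6)$.
\end{example}

We store multisets in balanced search trees with subtree sizes, made persistent by path copying~\cite{DSST}. Copying a multiset takes constant time. Evaluating $T(y)$, inserting, deleting, and computing $T\circ v$ each take $\cO(\log n)$ time and create $\cO(\log n)$ nodes.

\subparagraph*{The alignment graph of a block.}
A \emph{block} is a contiguous part $B$ of the array. Let $v_1<\dots<v_q$ be its distinct values. Its alignment graph has vertices $(x,z)$ for $0\le x\le|B|$ and $0\le z\le q$. It contains the grid edges from $(x,z)$ to $(x+1,z)$ and to $(x,z+1)$, and a diagonal from $(x-1,z-1)$ to $(x,z)$ whenever $B[x]=v_z$. This graph is planar.

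For $i\le j$, let $d(i,j)$ be the LIS length of the elements of $B$ with values in $[v_i,v_j]$. This is the largest number of diagonals on a path from $(0,i-1)$ to $(|B|,j)$.

\begin{lemma}[Tiskin~\cite{Tiskin}]\label{lem:tiskin}
A block $B$ of length $b\ge2$ can be preprocessed in $\cO(b\log^2b)$ time and $\cO(b\log b)$ space so that any $d(i,j)$ can be returned in $\cO(\log b)$ time.
\end{lemma}

Tiskin's result is stated for permutations. In $\cO(b\log^2 b)$ time it computes $\cO(b)$ points such that the LCS of the permutation with any substring of $1,2,\dots,b$ is given by one dominance count, which a range tree answers. To apply it to $B$, replace each element by its rank, giving the smaller rank to the later of two equal elements. Increasing subsequences are preserved, and $[v_i,v_j]$ becomes an interval of ranks.

\begin{lemma}\label{lem:monge}
If $i<i'\le j<j'$, then $d(i,j')+d(i',j)\le d(i,j)+d(i',j')$.
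\end{lemma}
\begin{proof}
Take optimal paths for $d(i,j')$ and $d(i',j)$. The first starts at a smaller row than the second and ends at a larger one, so by planarity they share a vertex. Exchanging their suffixes at this vertex gives paths for $(i,j)$ and $(i',j')$ with the same total number of diagonals.
\end{proof}

\subparagraph*{Voronoi diagrams.}
Let $S\subseteq\{1,\dots,q\}$ be a set of \emph{sites} with weights $\omega(i)$. For $1\le j\le q$, define
\[
\psi_S(j)=\max\{\omega(i)+d(i,j): i\in S,\ i\le j\},
\]
where the maximum of the empty set is $-\infty$. Assigning each $j$ to the largest site that attains this maximum gives the additively weighted Voronoi diagram of $S$, restricted to the last column of the block. The next two lemmas describe what the diagram computes and how its cells are ordered.

\begin{lemma}\label{lem:voronoi}
Let $S=\{1,\dots,q\}$ and $\omega(i)=T(v_i^-)$. If $y<v_1$, then $(T\circ B)(y)=T(y)$. Otherwise, if $v_j$ is the largest value of $B$ that is at most $y$, then
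\[
(T\circ B)(y)=\max\{T(y),\,\psi_S(j)\}.
\]
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:formula}. A subsequence that starts with $v_i$ and ends at or below $y$ contributes at most $\omega(i)+d(i,j)$. Conversely, a subsequence attaining $d(i,j)$ is nonempty and starts at or above $v_i$, so it contributes at least $\omega(i)+d(i,j)$.
\end{proof}

\begin{lemma}\label{lem:border}
Let $L$ and $R$ be sets of sites with $\max L<\min R$. Say that $R$ \emph{wins at} $j$ if $\psi_R(j)$ is finite and $\psi_R(j)\ge\psi_L(j)$. If $R$ wins at $j$, then it wins at every $j'>j$.
\end{lemma}
\begin{proof}
Let $i'\in R$ attain $\psi_R(j)$. Each $i\in L$ satisfies $i<i'\le j$ and $\omega(i)+d(i,j)\le\omega(i')+d(i',j)$. By Lemma~\ref{lem:monge},
\[
\omega(i)+d(i,j')\le\omega(i)+d(i,j)+d(i',j')-d(i',j)\le\omega(i')+d(i',j')\le\psi_R(j').\qedhere
\]
\end{proof}

\section{The Data Structure}

This section presents the data structure and its query algorithms. Updates are the subject of Section~\ref{sec:update}.

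\subparagraph*{Voronoi trees.}
An explicit list of Voronoi cells would be too expensive to maintain, since shifting many weights at once may create or destroy many cells. We use the following representation instead. The \emph{Voronoi tree} of $S$ is a balanced binary tree whose leaves are the sites in increasing order. Consider an internal node whose children hold the sites $L$ and $R$. It stores its \emph{border}: the least $j$ at which $R$ wins against $L$, or $q+1$ if there is none. The weights are not stored in the tree.

\begin{lemma}\label{lem:tree}
Suppose that any $\omega(i)$ and any $d(i,j)$ can be retrieved in $\cO(\log n)$ time. Then:
\begin{enumerate}
\item[(a)] given the Voronoi tree, any $\psi_S(j)$ can be computed in $\cO(\log n)$ time;
\item[(b)] the tree can be built in $\cO(|S|\log^2n)$ time;
\item[(c)] after the same number is added to the weights of all sites in a given suffix of $S$, the tree can be repaired in $\cO(\log^3n)$ time.
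\end{enumerate}
\end{lemma}
\begin{proof}
For (a), descend from the root, moving to the right child exactly when $j$ is at least the border. By Lemma~\ref{lem:border}, the chosen child has the same value of $\psi$ at $j$ as its parent. At the leaf $i$, return $\omega(i)+d(i,j)$ if $i\le j$ and $-\infty$ otherwise. The same procedure evaluates $\psi$ for the sites of any subtree whose borders are correct.

Once the subtrees of both children of a node are correct, we can therefore test in $\cO(\log n)$ time whether the right child wins at a given $j$. By Lemma~\ref{lem:border}, a binary search finds the border of the node in $\cO(\log^2n)$ time. Processing all nodes from the bottom up proves (b).

For (c), observe that a border does not change if all sites below its node are shifted by the same amount, or if none is. Each remaining node is an ancestor of both the first shifted site and its predecessor. There are $\cO(\log n)$ such nodes, and we recompute their borders from the bottom up.
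\end{proof}

\subparagraph*{The blocks.}
Let $b=\Theta(\sqrt{n\log n})$. We keep $A$ partitioned into $m=\cO(n/b)$ blocks $B_1,\dots,B_m$, each of length $\cO(b)$. A block may be empty. Let $T_0=\emptyset$ and $T_k=T_{k-1}\circ B_k$. For each $k\in[1,m]$ we store:
\begin{enumerate}
\item the elements of $B_k$, its sorted distinct values, and the structure of Lemma~\ref{lem:tiskin};
\item the multiset $T_k$, as a persistent search tree;
\item the Voronoi tree of $B_k$, with all indices $i$ as sites and with weights $\omega(i)=T_{k-1}(v_i^-)$.
\end{enumerate}
A weight is retrieved by one search in the tree that currently represents $T_{k-1}$, so Lemma~\ref{lem:tree} applies.

\begin{lemma}\label{lem:build}
Given $T_{k-1}$ and the elements of $B_k$, the three items for $B_k$ can be computed in $\cO(b\log^2n)$ time. The entire structure can be built in $\cO(n\log^2n)$ time and then occupies $\cO(n\log n)$ space.
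\end{lemma}
\begin{proof}
Items 1 and 3 are given by Lemmas~\ref{lem:tiskin} and~\ref{lem:tree}(b). For item 2, apply the $\cO(b)$ elements of $B_k$ to a copy of $T_{k-1}$, which creates $\cO(b\log n)$ nodes. Summing over the blocks gives the remaining bounds.
\end{proof}

\subparagraph*{Query.}
The LIS length of $A$ is $|T_m|$. For a query $(j,y)$, we scan the list of blocks to find the block $B_k$ containing position $j$. We apply its elements up to position $j$ to a temporary copy of $T_{k-1}$ and count the thresholds that are at most $y$. This takes $\cO(m+b\log n)=\cO(\sqrt n\log^{3/2}n)$ time.

The update algorithm relies on one more query, which does not read $T_k$. It can therefore be used while $T_k$ is out of date.

\begin{lemma}\label{lem:score}
If the Voronoi tree of $B_k$ is correct for the current $T_{k-1}$, then $\Score(k,y)=(T_{k-1}\circ B_k)(y)$ can be computed in $\cO(\log n)$ time.
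\end{lemma}
\begin{proof}
Locate $y$ among the values of $B_k$ and combine Lemmas~\ref{lem:voronoi} and~\ref{lem:tree}(a).
\end{proof}

\section{An Efficient Update Algorithm}\label{sec:update}

We now show how to process an update in $\cO(b\log^2n+m\log^3n)$ time. We begin with the shape of the change. Adding a threshold $a$ to $T$ raises $T(y)$ by one for all $y\ge a$. The next lemma says that a change of this form keeps its form after any number of steps, unless it disappears. The extra threshold marks one side of the cell discussed in the introduction.

\begin{lemma}\label{lem:one}
For every multiset $T$, value $a$, and sequence $B$, either $(T+a)\circ B=T\circ B$, or $(T+a)\circ B=(T\circ B)+a'$ for some value $a'$.
\end{lemma}
\begin{proof}
By induction, it suffices to consider a single value $v$. Let $t$ be the smallest element of $T$ that is at least $v$, with $t=\infty$ if there is none. If $a<v$ or $a\ge t$, then the step removes the same value, or nothing, from $T$ and from $T+a$. Hence $(T+a)\circ v=(T\circ v)+a$. Otherwise $v\le a<t$. The step then removes $a$ from $T+a$, and $(T+a)\circ v=T+v$. This equals $(T\circ v)+t$ if $t\ne\infty$, and $T\circ v$ if $t=\infty$.
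\end{proof}

\begin{example}
Let $T=\{2,6\}$ and $B=(4,1,7)$, so that $T\circ B=\{1,4,7\}$. Then $(T+5)\circ B=\{1,4,6,7\}$. The extra threshold enters the block as $5$ and leaves it as $6$.
\end{example}

Exchanging the roles of the two multisets shows that removing one threshold from $T$ removes at most one threshold from $T\circ B$ and adds none. An update of the array amounts to one change of each kind.

\begin{lemma}\label{lem:two}
Suppose that one element is inserted into or deleted from $B_k$. Then the new multiset $T_k$ is obtained from the old one by adding at most one threshold and then removing at most one. These thresholds can be found in $\cO(b\log n)$ time.
\end{lemma}
\begin{proof}
Let the two versions of $B_k$ be $XY$ and $XvY$, and let $U=T_{k-1}\circ X$. The two versions of $T_k$ are $U\circ Y$ and $(U\circ v)\circ Y$. The multiset $U+v$ contains both $U$ and $U\circ v$, and exceeds each by at most one element. By Lemma~\ref{lem:one}, $(U+v)\circ Y$ contains both versions of $T_k$ and exceeds each by at most one element. Thus each version has at most one element that is missing from the other.

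To find these elements, apply both versions of $B_k$ to temporary copies of $T_{k-1}$ and record the $\cO(b)$ additions and removals made in each run. Sorting the records and cancelling equal ones gives the difference between the two results.
\end{proof}

The procedure $\Trace(k,a,s)$ in Algorithm~\ref{alg:trace} adds $a$ to $T_k$ if $s=+1$, or removes it if $s=-1$, and carries this change through all later blocks. Call a block $B_r$ \emph{consistent} if the stored multisets satisfy $T_r=T_{r-1}\circ B_r$ and the Voronoi tree of $B_r$ is correct for the stored $T_{r-1}$.

\begin{algorithm}[h]
\caption{$\Trace(k,a,s)$}\label{alg:trace}
\begin{algorithmic}[1]
\Loop
  \State add $a$ to $T_k$ if $s=+1$; otherwise remove one copy of $a$ from $T_k$\label{line:change}
  \If{$k=m$} \Return \EndIf
  \State $k\gets k+1$
  \State repair the Voronoi tree of $B_k$ for a shift of the sites $i$ with $v_i>a$\label{line:repair}
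  \If{$\Score(k,\infty)=|T_k|$} \Return\label{line:stop} \EndIf
  \State $a\gets$ the least $y$ in $T_{k-1}$, $B_k$, or $T_k$ such that $\Score(k,y)\ne T_k(y)$\label{line:search}
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:trace}
Suppose that all blocks after $B_k$ are consistent, and that $a\in T_k$ if $s=-1$. Then $\Trace(k,a,s)$ makes the requested change to $T_k$, leaves all blocks after $B_k$ consistent, and takes $\cO(m\log^3n)$ time.
\end{lemma}
\begin{proof}
Consider an iteration just after $k$ has been incremented. Line~\ref{line:change} has changed $T_{k-1}$ by one copy of $a$, and before this change $B_k$ was consistent. The weight $T_{k-1}(v_i^-)$ has changed by $s$ if $v_i>a$, and is unchanged otherwise. The affected sites form a suffix, so line~\ref{line:repair} takes $\cO(\log^3n)$ time by Lemma~\ref{lem:tree}(c). From then on, Lemma~\ref{lem:score} lets us evaluate $T'=T_{k-1}\circ B_k$ at any point in $\cO(\log n)$ time.

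By Lemma~\ref{lem:one}, there are two cases. In the first, $T'$ equals the stored $T_k$. Then $B_k$ is consistent, the later blocks are unaffected, and we stop in line~\ref{line:stop}.

In the second case, $T'$ is the stored $T_k$ with one threshold $a'$ added (if $s=+1$) or removed (if $s=-1$). The sizes differ, so we reach line~\ref{line:search}. We have
\[
T'(y)\ne T_k(y)\quad\text{if and only if}\quad y\ge a'.
\]
An added threshold belongs to $T'$, and hence to $T_{k-1}$ or $B_k$. A removed threshold belongs to $T_k$. Thus line~\ref{line:search} finds exactly $a'$. As the tested condition is monotone in $y$, one binary search in each of the three sorted collections suffices, at a total cost of $\cO(\log^2n)$. The next execution of line~\ref{line:change} turns $T_k$ into $T'$, which makes $B_k$ consistent, and the argument repeats for $B_{k+1}$. There are at most $m$ iterations.
\end{proof}

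Algorithm~\ref{alg:update} puts the pieces together. The procedure \textsc{Recut} in its last line keeps the blocks balanced and is described below.

\begin{algorithm}[h]
\caption{\textsc{Update}}\label{alg:update}
\begin{algorithmic}[1]
\State find the block $B_k$ in which the update takes place
\State find the threshold $a$ that $T_k$ gains and the threshold $a'$ that it loses (Lemma~\ref{lem:two})
\State update the elements of $B_k$ and rebuild its items 1 and 3
\If{$a$ exists} $\Trace(k,a,+1)$ \EndIf
\If{$a'$ exists} $\Trace(k,a',-1)$ \EndIf
\State \textsc{Recut}
\end{algorithmic}
\end{algorithm}

The blocks before $B_k$ are unaffected by the update, and so is $T_{k-1}$. After the two calls to \Trace, the stored $T_k$ has its new value, so $B_k$ is consistent. By Lemma~\ref{lem:trace}, so are all later blocks. Between the two calls, the stored multisets need not describe prefixes of any version of $A$. This is harmless, because Lemmas~\ref{lem:voronoi} and~\ref{lem:one} hold for arbitrary multisets.

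\subparagraph*{Keeping the blocks balanced.}
Two issues remain. Blocks may grow too long, and the trees $T_k$ share fewer nodes as they are modified separately. We resolve both by repeatedly sweeping the array from left to right.

At the start of a sweep, we set $b=\lceil\sqrt{n\log n}\rceil$ and place a finger before the first block. A call to \textsc{Recut} turns the first $b$ elements after the finger into a new block. It computes the three items of this block from the multiset at the finger, as in Lemma~\ref{lem:build}, and moves the finger past it. Old blocks that have been used up are discarded. At most one old block loses only a prefix. Its remainder keeps the multiset at its right end, and we rebuild its items 1 and 3. When at most $b$ elements remain after the finger, they replace all remaining blocks by a single block, and the sweep ends. All blocks are consistent after each call. We regard the initial construction as a completed sweep.

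\begin{lemma}\label{lem:sweep}
At all times there are $\cO(n/b)$ blocks, each of length $\cO(b)$, and the structure occupies $\cO(n\log n)$ space. A call to \textsc{Recut} takes $\cO(b\log^2n)$ time.
\end{lemma}
\begin{proof}
Each update adds at most one element after the finger, and each call other than the last moves the finger past $b$ elements. A sweep therefore lasts for $\cO(n/b)$ updates. In particular, $n$ and $b$ change by at most a constant factor over two consecutive sweeps.

Every block was created in the current or the previous sweep, or is the remainder of such a block. Hence there are $\cO(n/b)$ blocks. Each started with $\cO(b)$ elements and has since gained $\cO(n/b)=\cO(b)$ more. The time bound follows from Lemma~\ref{lem:build}.

Items 1 and 3 take $\cO(n\log n)$ space in total. For item 2, note that every tree before the finger was derived from the empty tree $T_0$ by operations performed in the current sweep. When a sweep ends, no node created before it is therefore reachable, and the memory pool used by the preceding sweep can be reused. An update creates $\cO((b+m)\log n)=\cO(b\log n)$ nodes, so two sweeps create $\cO(n\log n)$ nodes.
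\end{proof}

By Lemmas~\ref{lem:build}, \ref{lem:two}, \ref{lem:trace}, and~\ref{lem:sweep}, the worst-case time of an update is
\[
\cO\!\left(b\log^2n+\frac nb\log^3n\right)=\cO(\sqrt n\log^{5/2}n),
\]
and Theorem~\ref{thm:main} follows.

\begin{corollary}\label{cor:lcs}
The LCS length of two strings of total length $n$, neither of which repeats a letter, can be maintained deterministically under edits to both strings in $\cO(\sqrt n\log^{5/2}n)$ worst-case time per edit.
\end{corollary}
\begin{proof}
Let $A$ list the common letters in the order of the first string, and compare letters by their order in the second string. The LCS length is the LIS length of $A$. An order-maintenance structure~\cite{DS} provides comparisons in constant worst-case time. An edit causes $\cO(1)$ insertions and deletions in $A$, whose positions are found with balanced search trees, and it preserves the relative order of all other letters.
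\end{proof}

\section{Range Queries in Sublinear Time}\label{sec:range}

We now turn to Theorem~\ref{thm:range}. Let $h=\lceil n^{2/3}\rceil$ and $P=\lceil n^{5/6}\rceil$. We rebuild the structure and reset these parameters after $n/2$ updates. Fix a query $(i,j,x,y)$ and let $\lambda$ be its answer. We use Voronoi diagrams with few sites when $\lambda\le h$, and a random sample together with Theorem~\ref{thm:main} otherwise. The use of sampling to hit a long increasing subsequence follows~\cite{KS,KR}.

\subparagraph*{Short answers.}
We partition $A$ into $\cO(n/P)$ blocks of length at most $2P$, splitting a block in half when it becomes too long. Each block stores its sorted values and the structure of Lemma~\ref{lem:tiskin}. An update rebuilds at most two blocks, in $\cOtilde(P)$ time.

\begin{lemma}\label{lem:short}
The number $\min\{\lambda,h\}$ can be computed in $\cOtilde(P+nh/P)$ time.
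\end{lemma}
\begin{proof}
Let $A'$ be $A[i\dd j]$ without the elements smaller than $x$, so that $\lambda=(\emptyset\circ A')(y)$. We process $A'$ from left to right and keep only the $h$ smallest thresholds. This is valid because, by Lemma~\ref{lem:formula}, the function $\min\{h,(T\circ B)(\cdot)\}$ depends on $T$ only through $\min\{h,T(\cdot)\}$. The at most two blocks that are only partly inside $[i,j]$ are processed element by element, in $\cOtilde(P)$ time.

Consider a block $B$ that lies entirely inside $[i,j]$, and let $T$ be the current multiset, with $|T|\le h$. Let $B'$ be $B$ without the elements smaller than $x$. If $B'$ is empty, we skip it. Otherwise its distinct values are $v_f,\dots,v_q$ for some $f$, and the numbers $d(\cdot,\cdot)$ on these indices are the same for $B'$ as for $B$. We apply Lemma~\ref{lem:voronoi} to $B'$, but keep only the following sites: $f$ and, for each $t\in T$, the least $r\ge f$ with $v_r>t$, if it exists.

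Discarding the other sites does not change $\psi$. Indeed, take a discarded site $r$ and the largest retained site $r'<r$. No threshold lies in $[v_{r'},v_r)$, so the two sites have the same weight. Moreover, $d(r',z)\ge d(r,z)$ for all $z\ge r$.

We build the Voronoi tree of these at most $h+1$ sites in $\cO(h\log^2n)$ time, after which we can evaluate $(T\circ B')(z)$ in $\cO(\log n)$ time. The $k$-th smallest threshold of $T\circ B'$, if it exists, is the least $z$ in $T$ or $B'$ with $(T\circ B')(z)\ge k$. We find it by binary search for each $k\le h$. Thus each of the $\cO(n/P)$ blocks costs $\cOtilde(h)$ time. At the end we return $T(y)$.
\end{proof}

\subparagraph*{Long answers.}
Fix a constant $c\ge1$. At each rebuilding, we mark every element independently with probability $\min\{1,c\ln n/h\}$. Each element inserted later is marked with the same probability. The expected number of marked elements is $\cOtilde(n/h)$.

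For a marked element at position $p$, define an array $A_p$ of the same length as $A$. It has $A_p[k]=A[k]$ if $k>p$ and $A[k]>A[p]$. All its other entries hold a dummy value that exceeds every real value. We maintain $A_p$ using Theorem~\ref{thm:main}. If $p\le j$ and $A[p]\le y$, then the query $(j,y)$ on $A_p$ returns the length of the longest increasing continuation of $A[p]$ with positions at most $j$ and values at most $y$. A second instance, with the orders of positions and of values both reversed, gives the longest increasing subsequence that can precede $A[p]$, with positions at least $i$ and values at least $x$.

\begin{lemma}\label{lem:long}
In $\cOtilde(n^{3/2}/h)$ expected time we can compute a number $\lambda'\le\lambda$. If $\lambda>h$, then $\lambda'=\lambda$ with probability at least $1-n^{-c}$.
\end{lemma}
\begin{proof}
For each marked element inside the query range, add one to the sum of the answers of its two instances. This is the length of the longest increasing subsequence in the range that contains that element. Let $\lambda'$ be the largest of these numbers, or $0$ if there are none. Each marked element costs $\cOtilde(\sqrt n)$ time.

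If $\lambda>h$, fix an optimal subsequence independently of the marks. We have $\lambda'=\lambda$ whenever one of its elements is marked. The probability that none is marked is at most $e^{-c\ln n}=n^{-c}$.
\end{proof}

\subparagraph*{The combined structure.}
We answer a query with the larger of the numbers from Lemmas~\ref{lem:short} and~\ref{lem:long}. It equals $\lambda$ with high probability, and the expected time is
\[
\cOtilde\!\left(P+\frac{nh}{P}+\frac{n^{3/2}}{h}\right)=\cOtilde(n^{5/6}).
\]

An update of $A$ causes one update in each instance, and we adjust the stored position of each marked element in constant time. This takes $\cOtilde(n^{3/2}/h)$ expected time, in addition to the $\cOtilde(P)$ time for the blocks. When a marked element is deleted, we discard its instances. An inserted element needs two new instances with probability $\cOtilde(1/h)$, which adds $\cOtilde(n/h)$ expected time. The expected space and the expected time of a rebuilding are both $\cOtilde(n^2/h)=\cOtilde(n^{4/3})$, so rebuilding adds $\cOtilde(n^{1/3})$ amortized time per update. This establishes Theorem~\ref{thm:range}.

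\end{document}
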